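# Periodically perturbed chaotic flows are either autonomous or robustly heterodimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider flows with a horseshoe that satisfy two explicit non-degeneracy conditions. In dimension three these conditions are open and dense, up to time reversal. We prove a dichotomy for *every* $C^3$-small time-periodic perturbation of such a flow: either the period map is, on the continuation of the horseshoe, again the time map of a flow, or it has a $C^1$-robust heterodimensional cycle. The second case is open and dense in $C^r$ ($r=3,\dots,\infty,\omega$) and is detected by a Melnikov integral. In the classical Lorenz system with $\rho=28+\varepsilon\cos\Omega t$ it occurs, inside the attractor, for all frequencies outside a discrete set and all small $\varepsilon\neq0$. We also prove a $C^\infty$ connecting lemma for periodically perturbed Lorenz attractors. It shows that the robust cycle involves the saddle fixed point for an open and dense set of perturbations.

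## 1 Main results

Two hyperbolic basic sets of a diffeomorphism form a heterodimensional cycle if their indices (unstable dimensions) differ and the unstable set of each meets the stable set of the other. The cycle is *robust* if the continuations of the two sets form a cycle for every $C^1$-close map. Robust cycles go back to Abraham and Smale [AS], and the mechanism behind them, the blender, was found by Bonatti and Díaz [BD1]. A cycle between periodic orbits of adjacent indices yields a robust one after a perturbation that is small in $C^1$ [BD2], or in any $C^r$ [LT2]. Certain homoclinic tangencies do the same [LLST]. Palis [Pa] conjectured that tangencies and heterodimensional cycles are $C^r$-dense away from hyperbolicity.

Periodic forcing of a chaotic flow is a natural source of such dynamics, since it turns the neutral flow direction into a central direction that may contract or expand. Bonatti and Díaz [BD1] used this for Anosov flows. Li and Turaev [LT1] proved that a symmetric Lorenz-like attractor admits arbitrarily small periodic perturbations with heterodimensional cycles. These results construct *some* perturbations with cycles. They do not say how common such perturbations are, or whether a given forcing is one of them. In this paper we describe all small perturbations.

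Let $X$ be a $C^\infty$ vector field in $\mathbb R^D$, $D\ge3$, with flow $\phi_t$. All maps are considered on a fixed bounded region. Let $L=\{p(t)\}$ be a periodic orbit of period $\ell$ with non-trivial multipliers $\gamma,\lambda_1,\dots,\lambda_{D-2}$.

**(C1)** $|\gamma|>1$, $|\gamma\lambda_i|<1$ for all $i$, and $L$ has a transverse homoclinic orbit $q(t)$.

We parametrise $q$ so that $q(t)-p(t)\to0$ as $t\to+\infty$. On a hyperbolic set of the flow, let $\alpha$ be the covector field that equals $1$ on $X$ and vanishes on the strong stable and strong unstable directions. Along orbits it solves the adjoint equation $\dot\alpha=-\alpha\,\mathrm DX$. Fix a non-zero solution $\beta(t)$ of this equation along $L$ that vanishes on the tangent spaces to $W^s(L)$.

The difference $\alpha(q(t))-\alpha(p(t))$ tends to zero and solves the adjoint equation along $L$ up to an error $O(\|q-p\|)$. By (C1), the error decays exponentially faster than $|\gamma|^{-t/\ell}$. The Floquet decomposition therefore gives a number $\Delta$ such that
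$$\alpha(q(t+n\ell))=\alpha(p(t))+\gamma^{-n}\big(\Delta\,\beta(t)+o(1)\big),\qquad n\to+\infty. \tag{1}$$

**(C2)** $\Delta\ne0$.

**Theorem 1.** *Let $X$ satisfy (C1) and (C2). There is a suspended horseshoe $\Lambda$ containing $L$ and $q$ such that, for every $T>0$, the map $\phi_T$ has a $C^3$-neighbourhood $\mathcal U$ with the following property. For each $f\in\mathcal U$ the maximal invariant set $\Lambda_f$ of $f$ near $\Lambda$ is transitive, and exactly one of the following holds.*

*(i) The map $f|_{\Lambda_f}$ is the time-$T$ map of a continuous flow topologically equivalent to $\phi|_\Lambda$.*

*(ii) The set $\Lambda_f$ contains hyperbolic periodic orbits of index 2, and a basic set $\Lambda_1$ of index 1 that forms a robust heterodimensional cycle with each of them.*

In case (i) we call $f$ *autonomous*. Condition (C2) cannot be omitted. The time-one map of a horseshoe with return time $1$ can be perturbed into a hyperbolic map by adding Morse–Smale dynamics in the flow direction.

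**Corollary 1.** *For $r=3,\dots,\infty,\omega$, case (ii) holds on an open and dense set of the $C^r$ maps in $\mathcal U$. In particular, for an open and dense set of three-dimensional flows with a horseshoe, robust heterodimensional cycles are $C^r$-open and dense in a whole neighbourhood of each time-$T$ map.*

Thus the Palis conjecture holds in $\mathcal U$, with robust cycles, in each of these regularity classes.

Since Theorem 1 involves no additional perturbation, it applies to a given equation
$$\dot\xi=X(\xi)+\varepsilon Y(\xi,t),\qquad Y(\xi,t+T)=Y(\xi,t), \tag{2}$$
with $Y$ smooth. Write $\alpha Y(\xi,t)$ for the value of $\alpha(\xi)$ on $Y(\xi,t)$, and set
$$M(s)=\int_{-\infty}^{\infty}\big[\alpha Y(q(t+s+\ell),t)-\alpha Y(q(t+s),t)\big]\,dt .$$
The integrand decays exponentially, because $\alpha$ is Hölder.

**Theorem 2.** *Let $X$ satisfy (C1) and (C2). If $M\not\equiv0$, then the period map of (2) is in case (ii) for all sufficiently small $\varepsilon\ne0$. If $Y=Y_0(\xi)\cos\Omega t$ and $Y_0$ is transverse to $W^s(L)$ at some point of $L$, then $M\not\equiv0$ for all $\Omega>0$ outside a set with no finite accumulation point.*

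We now turn to Lorenz-like systems, meaning flows in $\mathbb R^3$ described by the Afraimovich–Bykov–Shilnikov model [ABS]. We use the following features of this model.

There is a saddle equilibrium $O$ whose two unstable separatrices first meet a rectangular cross-section $\Pi$ at points $M_1$ and $M_2$. The flow is singular hyperbolic in a compact absorbing domain $\mathcal D$: it has a strong-stable foliation and expands areas transverse to it. The domain $\mathcal D$ is disjoint from $\partial\Pi$, and $O$ is the only complete orbit in $\mathcal D$ that misses $\Pi$. The strong-stable leaves project along the flow to the level curves of a coordinate $u$ on $\Pi$. The curve $\{u=0\}$ lies in $W^s(O)$, all other points of $\Pi$ return to its interior, and the return map induces an expanding map $\mathcal G$ of the variable $u$. We assume the following.

**(C3)** The divergence of $X$ is negative and the strong-stable foliation is $C^1$.

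**(C4)** The map $\mathcal G$ has a periodic point $u_0$ with dense preimages. The images of any neighbourhood of $u_0$ cover both $0$ and some point of the forward orbit of $\mathcal G(+0)$.

The classical Lorenz system satisfies these assumptions. Tucker [Tu] verified the geometric model and showed that $\mathcal G$ is locally eventually onto, which implies (C4); see [LMP, Section 2]. The smoothness of the foliation is proved in [AM].

Turaev and Shilnikov [TS] showed that the period map $f$ of a small periodic perturbation has a unique chain-transitive attractor $\mathcal A_f$ in $\mathcal D$. It is the set of points attainable, by pseudo-orbits with arbitrarily small jumps, from the fixed point that continues $O$. We also denote this fixed point by $O$.

**Theorem 3.** *Let a Lorenz-like system satisfy (C3) and (C4). Then the periodic orbit $L$ over $u_0$ has a homoclinic orbit satisfying (C1) and (C2). Moreover, for every $T>0$ there are an integer $k\geq3$ and a $C^k$-neighbourhood $\mathcal V\subset\mathcal U$ of $\phi_T$ with the following properties.*

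*(a) $\Lambda_f\subset\mathcal A_f$ for every $f\in\mathcal V$.*

*(b) Let $k\le r\le\infty$. For an open and dense set of $C^r$ maps in $\mathcal V$, the point $O$ belongs to a basic set which forms, inside $\mathcal A_f$, a robust heterodimensional cycle with an index-2 periodic orbit. Maps having a heterodimensional cycle between $O$ itself and an index-2 periodic orbit are $C^r$-dense in $\mathcal V$.*

In [LT1], density of cycles was obtained in certain open sets of symmetric maps, under an eigenvalue condition that fails for the classical Lorenz system. Here it holds in a full neighbourhood and no symmetry is needed, but we assume (C3) and (C4). By (a) and Corollary 1, robust cycles in the attractor are also open and dense in the analytic class.

**Corollary 2.** *For every $\Omega>0$ outside a set with no finite accumulation point, there is $\varepsilon_0>0$ such that for $0<|\varepsilon|<\varepsilon_0$ the attractor of the period map of*
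$$\dot x=10(y-x),\qquad \dot y=(28+\varepsilon\cos\Omega t)x-y-xz,\qquad \dot z=xy-\tfrac83z$$
*contains a robust heterodimensional cycle.*

We do not estimate $\varepsilon_0$ or locate the exceptional frequencies.

The proof of Theorem 1 goes as follows. Modulo strong-stable leaves, the forced system is a skew product over a shift, whose fibre is the phase of the forcing. Condition (C2) gives a spectral gap for an associated transfer operator, uniformly in the perturbation. This provides an invariant density, and shows that the preimages of every point become dense exponentially fast. Measured with this density, the central derivatives of the two inverse branches have mean 1. If both equal 1 everywhere, then $f$ is autonomous. Otherwise every point has a backward orbit that expands the fibres, which is the covering property of a blender, and another that contracts them. For Theorem 3 we compare the expansion of areas with Yomdin's bound on volume growth, applied to the surface swept by $W^u(O)$ as a parameter varies.

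Several ideas are borrowed. Condition (C2) is a form of Dolgopyat's non-integrability condition [Do]. Tsujii and Zhang [TZ] used a uniform spectral gap to prove transitivity near time-one maps of generic conservative three-dimensional Anosov flows, and like them we play exponential convergence against slow distortion. Alternatives between rigidity and central exponents of both signs are known from the invariance principle [AV, BFT, CP]; those results concern invariant measures. Systems of circle maps close to rotations are studied in [BR]. A $C^r$ connecting lemma for autonomous Lorenz flows is proved in [STW]. After forcing, homoclinic tangencies can appear, and the expanding one-dimensional quotient used there is no longer available.

Section 2 reduces the problem to a pair of annulus maps, and Section 3 studies their transfer operator. Theorems 1 and 2 are proved in Section 4. Section 5 contains the connecting lemma, and Section 6 the proof of Theorem 3.

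## 2 The first return map

Rescale time so that $T=1$, and let $S^1=\mathbb R/\mathbb Z$. A map $f$ close to $\phi_1$ is the end of the isotopy $\phi_t\circ(\mathrm{id}+\chi(t)(\phi_{-1}\circ f-\mathrm{id}))$, $0\le t\le1$, where $\chi=0$ near $0$ and $\chi=1$ near $1$. Hence $f$ is the period map of a forced system, and the forcing is $C^3$-small when $f-\phi_1$ is. The same formula, with the forced evolution in place of $\phi_t$, extends a $C^1$-small perturbation of $f$ to a $C^1$-small perturbation of this evolution.

In Sections 2–4, the positive constants $C,c$ do not depend on the forcing. In Sections 2 and 3, $o(1)$ denotes a quantity that tends to zero with the $C^3$-size of the forcing. The convergence is uniform in all variables, except for an integer $N$ that will be fixed beforehand.

Take a cross-section to $L$ at $p(0)$, with coordinates $(x,z)\in\mathbb R\times\mathbb R^{D-2}$ in which the local unstable and stable manifolds are $\{z=0\}$ and $\{x=0\}$. On each of them choose a point of the orbit $q$ very close to the origin. Take a box slightly larger than is needed to contain these two points, and rescale it to $B=\{|x|\le x^*,\|z\|\le1\}$ with $x^*>1$.

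This is the usual construction of a horseshoe [Sh]. The return map to $B$ has two branches: branch $0$ makes one turn along $L$, and branch $1$ follows $q$. They can be written in the cross form $x=a_i(\bar x,z)$, $\bar z=b_i(\bar x,z)$. The ranges of $a_0$ and $a_1$ lie in disjoint closed subintervals of $(-1,1)$, and
$$\|\partial_za_i\|,\ \|\partial_{\bar x}b_i\|\le\delta,\qquad 0<|\partial_{\bar x}a_i|\le\mu_0,\qquad \|\partial_zb_i\|\le\mu_0|\partial_{\bar x}a_i|^{1+\nu}. \tag{3}$$
Here $\mu_0<1$ and $\nu\in(0,1)$ are fixed, while $\delta$ is as small as we wish. The last inequality comes from (C1). Let $\Lambda$ be the corresponding invariant set of the flow.

The forced system defines a return map $F$ on $B\times S^1$, where the last coordinate $\theta$ is the time of crossing. Put $y=(x,\theta)$. Then $F$ has the cross form $y=G_i(\bar y,z)$, $\bar z=Z_i(\bar y,z)$. It is $C^3$-close to the unforced map $F_0$, for which $G_i=(a_i,\bar\theta-t_i)$ and $Z_i=b_i$, with $t_i(\bar x,z)$ the flight time. The maps $F$ and $f$ are return maps of one flow on $\mathbb R^D\times S^1$. Therefore their orbits, basic sets, indices and intersections of invariant manifolds correspond to each other.

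We use the following consequences of normal hyperbolicity [HPS]. The maximal invariant set $\hat\Lambda$ of $F$ is a union of smooth circles, indexed by two-sided sequences of symbols $0,1$. We call $\omega_1\omega_2\dots$ the future and $\dots\omega_{-1}\omega_0$ the past of a point. There is a dominated splitting $E^{ss}\oplus E^c\oplus E^{uu}$, with $E^c$ tangent to the circles. The set $W$ of points whose forward orbits are defined for all times is a union of local strong-stable leaves, which are graphs over the $z$-ball. Each leaf contains exactly one point of $\hat\Lambda$ with any given past. All these objects depend continuously on $F$ in the $C^1$ topology.

**Lemma 1.** *Let $A=[-1,1]\times S^1$. After decreasing $\nu$, there exist a $C^{1+\nu}$ submersion $\pi$ from a neighbourhood of $W$ to $A$, whose fibres in $W$ are the strong-stable leaves, and embeddings $g_0,g_1:A\to\operatorname{int}A$ with disjoint images, such that $g_i\circ\pi\circ F=\pi$ on the part of $W$ in branch $i$. Moreover,*
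$$g_i(x,\theta)=(\varphi_i(x),\ \theta-\tau_i(x))+o(1)\quad\text{in }C^{1+\nu},\qquad 0<|\varphi_i'|<\mu<1, \tag{4}$$
*where $\varphi_i$, $\tau_i$ and $\mu$ do not depend on the forcing.*

*Proof.* A plane field $dy=e\,dz$ is invariant if, with $\bar e=e\circ F$,
$$e=\partial_zG_i+\partial_{\bar y}G_i\,\bar e\,(I-\partial_{\bar y}Z_i\,\bar e)^{-1}\partial_zZ_i .$$
Multiply the right-hand side by a function of $\bar x$ that equals $1$ on $[-1,1]$ and $0$ near $\pm x^*$, and extend the result by zero outside the domains of the branches. This defines an operator on fields $e$ on $B\times S^1$.

Give $d\theta$ a small weight in the norm, so that the derivatives of $t_i$ are negligible. By (3), the operator preserves a ball $\|e\|\le O(\delta)$, and its pointwise contraction rate is $(1+O(\delta))\|\partial_zb_i\|$. Also $\|\mathrm DF\|\le(1+O(\delta))|\partial_{\bar x}a_i|^{-1}$. The product of the contraction rate and $\|\mathrm DF\|^{1+\nu}$ is therefore less than $1$. By the invariant section theorem [HPS], the fixed point $e$ is bounded in $C^{1+\nu}$, uniformly in $F$. It depends continuously on $F$ in $C^0$, hence in $C^{1+\nu}$ with a smaller $\nu$.

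Define $\pi(y,z)$ by solving $dy/dr=e(y,rz)z$ from $r=1$ to $r=0$. This is a $C^{1+\nu}$ submersion. On $W$ the cut-off plays no role, so there $\pi$ is the projection to $\{z=0\}$ along strong-stable leaves. On branch $i$, the map $\pi\circ F|_{z=0}$ is a diffeomorphism near $W\cap\{z=0\}$. Let $g_i$ be its inverse, defined near $\pi(W)$. For $F_0$ the construction commutes with shifts of $\theta$, which gives the form (4).

Only the germs of the $g_i$ at $\pi(W)$ matter, so we may extend them as we please. For $F_0$, the set $\pi(W)$ is the product of a Cantor set and $S^1$. The maps $\varphi_i$ are monotone on this Cantor set, and their long compositions contract. Change the coordinate $x$ so that $|\varphi_i'|<\mu$ near the Cantor set. Stretch the finitely many remaining gaps so that each is more than $\mu^{-1}$ times as long as its images. Now extend $\varphi_i$ and $\tau_i$ to the whole interval, and extend $g_i$ by cutting off the term $o(1)$. ∎

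For a word $w=w_1\dots w_N$ put $g_w=g_{w_1}\circ\dots\circ g_{w_N}$. In the unforced case $g_w=(\varphi_w(x),\theta-\tau_w(x))$, and
$$\tau'_{w'w}=\tau'_w+\varphi'_w\cdot\tau'_{w'}\circ\varphi_w. \tag{5}$$
Hence the functions $\tau_w'$ are uniformly bounded, and they converge uniformly as $w$ is extended to the left to an infinite past.

**Lemma 2.** *There are words $w^0,w^1$ of equal length such that $|\tau'_w-\tau'_{w'}|\ge c$ on $[-1,1]$ whenever $w$ ends with $w^0$ and $w'$ ends with $w^1$.*

*Proof.* We work with $F_0$. On $\hat\Lambda$ the covector $d\theta-\alpha$ is invariant and has kernel $E^{ss}\oplus E^{uu}$. So it equals $\pi^*(d\theta-S\,dx)$, where the bounded function $S$ is the slope of $\mathrm D\pi(E^{uu})$. The Cantor set has no isolated points, so the identity $g_i\circ\pi\circ F_0=\pi$ may be differentiated on $W$. Invariance then gives $S\circ F_0=\tau_i'+\varphi_i'S$. By (5), $S$ is the limit of $\tau_w'$ along the past of the point.

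Let $x_0$ be the fixed point of $\varphi_0$, so that $\varphi_0'(x_0)=\gamma^{-1}$. At the homoclinic point with past $0^\infty10^n$, the value of $S$ differs from its value at $p(0)$ by $\gamma^{-n}(\tau'_{0^\infty1}-\tau'_{0^\infty})(x_0)$. The derivative $\mathrm D\pi$ is Lipschitz along $\{x=0\}$, and the homoclinic points approach $p(0)$ faster than $|\gamma|^{-n}$. Comparing with (1), we obtain
$$\Delta\neq0\iff\tau'_{0^\infty1}(x_0)\ne\tau'_{0^\infty}(x_0). \tag{6}$$

By continuity, these two functions differ on all of $\varphi_0^m([-1,1])$ for large $m$. By (5), the function $\tau'_{0^\infty10^m}-\tau'_{0^\infty}$ then has no zeros. Take $w^0=0^{j+1+m}$ and $w^1=0^j10^m$ with $j$ large. ∎

The set $K=\pi(W)$ is the union of circles $K_\omega=\{x=x_\omega(\theta)\}$, $\omega\in\{0,1\}^{\mathbb N}$. In the coordinates $(\omega,\theta)$ on $K$,
$$g_w(\omega,\theta)=(w\omega,\ h_{w,\omega}(\theta)).$$
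Put $J_w(\omega,\theta)=h'_{w,\omega}(\theta)$. Hölder norms on $K$ refer to the Euclidean metric of $A$.

By (4), $\mathrm Dg_i$ contracts a narrow cone around $\partial_\theta$. Hence the slope $x_\omega'(\theta)$ is $o(1)$. As an invariant section of a contraction, it is also uniformly Hölder on $K$. Decreasing $\nu$ once more, we get
$$\|J_i-1\|_{C^\nu(K)}=o(1). \tag{7}$$

Let $\omega^n$ be the sequence $\omega$ with its $n$-th symbol changed, and let $d_n(\omega,\theta)=|x_\omega(\theta)-x_{\omega^n}(\theta)|$.

**Lemma 3.** *Let $w,w'$ be words of length $N$. For small forcing the following estimates hold for all $n,j\ge1$, with constants independent of $N$.*

*(a) $d_1\ge c$, $\ d_{n+1}\ge cd_n$, $\ d_{n+j}\le C\mu^jd_n$, and $\partial_\theta d_n=o(1)$.*

*(b) $d_{n+N}\circ g_w\le C\mu^Nd_n$.*

*(c) The circle map $h_{w,\omega^n}^{-1}\circ h_{w,\omega}$ has a lift $\Theta_w$ with $\Theta_w'=1+o(1)$ and $|\Theta_w(\theta)-\theta|\le Cd_n$. If $w$ ends with $w^0$ and $w'$ ends with $w^1$, then $|\Theta_w-\Theta_{w'}|\ge cd_n$.*

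*Proof.* The maps $g_i^{-1}$ preserve a cone $|d\theta|\le C|dx|$ and, on this cone, expand $dx$ by at least $\mu^{-1}$. They are $C^{1+\nu}$, so their compositions have bounded distortion along horizontal segments.

Since the circles have slope $o(1)$, we have $\partial_\theta d_n=o(1)$. For the same reason, a curve tangent to the cone that joins $(\omega,\theta)$ to $K_{\omega^n}$ has $x$-extent $(1+o(1))d_n(\omega,\theta)$. Clearly $d_1,d_2\ge c$ and $d_{j+1}\le2\mu^j$. Applying $g^{-1}_{\omega_1\dots\omega_{n-1}}$ to the horizontal segment through $(\omega,\theta)$ and using bounded distortion, we get (a).

Now apply $g_w^{-1}$ to the horizontal segment from $g_w(\omega,\theta)$ to $K_{w\omega^n}$. The result is a curve tangent to the cone that joins $(\omega,\theta)$ to $(\omega^n,\Theta_w(\theta))$, and this fixes the lift. Expansion of $dx$ gives (b). The curve has slope $\tau_w'(x)+o(1)$, so
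$$\Theta_w(\theta)-\theta=\int_{x_\omega(\theta)}^{x_{\omega^n}(\theta)}\tau_w'(x)\,dx+o(1)\,d_n .$$
Part (c) follows from this formula, Lemma 2 and (7). ∎

## 3 Distribution of backward orbits

Let $d\omega$ be the Bernoulli measure with equal weights, and let $dm=d\omega\,d\theta$. The operator
$$\mathcal Lu=\tfrac12\big(J_0\cdot u\circ g_0+J_1\cdot u\circ g_1\big)$$
preserves integrals with respect to $m$.

Fix $0<s<\nu/2$. For a 1-periodic function $v$, put
$$[v]^2=\int_0^1\!\!\int_{\mathbb R}\frac{|v(\theta)-v(\theta')|^2}{|\theta-\theta'|^{1+2s}}\,d\theta'd\theta=\mathrm{const}\sum_{j\in\mathbb Z}|j|^{2s}|\hat v_j|^2 .$$
For $u\in C^\nu(K)$ we measure oscillation along and across the circles by
$$V(u)=\int[u(\omega,\cdot)]^2d\omega,\qquad H(u)=\sum_{n\ge1}\int\frac{|u(\omega,\theta)-u(\omega^n,\theta)|^2}{d_n^{2s}}\,dm .$$
Both quantities are at most $C\|u\|^2_{C^\nu}$. The Efron–Stein inequality for the product measure $m$ gives
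$$\|u\|_{L^2}^2\le C(V(u)+H(u))\qquad\text{if }\textstyle\int u\,dm=0. \tag{8}$$

Fix $u\in C^\nu(K)$ and $N\ge|w^0|$. Let $\mathbb E$ denote the average over words $w$ of length $N$. Put $v_w=u\circ g_w$ and
$$r_{w,n}(\omega,\theta)=v_w(\omega^n,\Theta_w(\theta))-v_w(\omega,\theta),\qquad R_w=\sum_{n}\int|r_{w,n}|^2d_n^{-2s}\,dm .$$
By the definition of $\Theta_w$, we have $r_{w,n}=u(w\omega^n,\theta_1)-u(w\omega,\theta_1)$ with $\theta_1=h_{w,\omega}(\theta)$. A change of variables, together with (7) and Lemma 3(b), gives
$$\mathbb EV(v_w)=(1+o(1))V(u),\qquad \mathbb ER_w\le C\mu^{2sN}H(u). \tag{9}$$
The constants here and in the next two lemmas do not depend on $N$.

**Lemma 4.** $H(v_w)\le2R_w+CV(v_w)$.

*Proof.* The map $\omega\mapsto\omega^n$ preserves $d\omega$ and $d_n$. By the triangle inequality, it is therefore enough to prove the following for fixed $\omega$. If $B_n$ are lifts of circle maps with $\frac12\le B_n'\le2$ and $|B_n(\theta)-\theta|\le Cd_n(\theta)$, then
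$$\sum_n\int_0^1|v\circ B_n-v|^2d_n^{-2s}\,d\theta\le C[v]^2 .$$

Compare both $v(\theta)$ and $v(B_n\theta)$ with $v(\theta')$, and average over $|\theta'-\theta|\le d_n(\theta)$. In the second comparison take $B_n\theta$ as the new variable, noting that $d_n(B_n\theta)\asymp d_n(\theta)$. The sum is then at most
$$C\iint|v(\theta)-v(\theta')|^2\sum_{n:\ Cd_n(\theta)\ge|\theta-\theta'|}d_n(\theta)^{-1-2s}\,d\theta'd\theta .$$
By Lemma 3(a), the inner sum is at most $C|\theta-\theta'|^{-1-2s}$. ∎

The next lemma is where (C2) is used. The functions $v_w$ and $v_{w'}$ are almost constant along curves of different slopes, so they can be close to each other only if they oscillate little.

**Lemma 5.** *If $w$ ends with $w^0$ and $w'$ ends with $w^1$, then*
$$V(v_w)\le C\big(V(v_w-v_{w'})+R_w+R_{w'}\big).$$

*Proof.* Put $v=v_w$ and $e=v_w-v_{w'}$. For given $\omega$ and $n$, let $B=\Theta_{w'}^{-1}\circ\Theta_w$. The definition of $r_{w,n}$ and $r_{w',n}$ gives
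$$v(\omega,B\theta)-v(\omega,\theta)=e(\omega,B\theta)-e(\omega^n,\Theta_w\theta)+r_{w,n}(\omega,\theta)-r_{w',n}(\omega,B\theta). \tag{10}$$

Fix a smooth real function $\chi\not\equiv0$ with zero integral, supported in $[-1,1]$. For $\theta_0\in[0,1]$ and $t\in(0,1]$, let $I=[\theta_0-3t,\theta_0+3t]$. For a periodic function $\psi$, define
$$\langle\psi\rangle=\frac1t\int\chi'\Big(\frac{\theta-\theta_0}t\Big)\psi(\theta)\,d\theta,\qquad \operatorname{osc}^2\psi=\inf_{a\in\mathbb R}\frac1t\int_I|\psi-a|^2d\theta .$$
Parseval's identity and Fubini's theorem give, respectively,
$$\iint\langle\psi\rangle^2\,\frac{d\theta_0\,dt}{t^{1+2s}}\ge c[\psi]^2,\qquad\iint\operatorname{osc}^2\psi\,\frac{d\theta_0\,dt}{t^{1+2s}}\le C[\psi]^2. \tag{11}$$

Let $\eta>0$ be small; the constants below do not depend on it. Given $(\omega,\theta_0,t)$, Lemma 3(a) provides an $n$ with
$$c\eta t\le d_n(\omega,\theta_0)\le\eta t, \tag{12}$$
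and the number of such $n$ is bounded. For small forcing, $d_n\asymp\eta t$ on all of $I$. By Lemma 3(c), $B\theta=\theta+b+o(1)t$ on $I$, where $b$ is a constant with $|b|\asymp\eta t$.

Multiply (10) by $t^{-1}\chi((\theta-\theta_0)/t)$ and integrate over $\theta$. After a change of variable, the left-hand side becomes $t^{-1}\int\Psi(\theta)v(\omega,\theta)\,d\theta$, where
$$\Psi=\chi\Big(\frac{B^{-1}\theta-\theta_0}t\Big)(B^{-1})'-\chi\Big(\frac{\theta-\theta_0}t\Big)=-\frac bt\,\chi'\Big(\frac{\theta-\theta_0}t\Big)+O(\eta^2).$$
The remainder is supported in $I$ and has zero integral. On the right-hand side of (10) we may subtract constants from the two terms with $e$, since $\int\chi=0$. Hence
$$\eta^2\langle v(\omega,\cdot)\rangle^2\le C\Big(\eta^4\operatorname{osc}^2v(\omega,\cdot)+\operatorname{osc}^2e(\omega,\cdot)+\operatorname{osc}^2e(\omega^n,\cdot)+\frac1t\int_I\big(r_{w,n}^2+r_{w',n}^2\big)d\theta\Big).$$

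Integrate this with respect to $t^{-1-2s}d\theta_0\,dt\,d\omega$, bounding the terms that depend on $n$ by their sums over all $n$ satisfying (12). Condition (12) is invariant under $\omega\mapsto\omega^n$, so by (11) both terms with $e$ contribute at most $CV(e)$. In the last term, given $(\omega,n,\theta)$, only $t\asymp d_n/\eta$ and $|\theta_0-\theta|\le3t$ occur. So this term contributes at most $C(R_w+R_{w'})$. By (11),
$$\eta^2V(v)\le C\eta^4V(v)+C\big(V(e)+R_w+R_{w'}\big).$$
It remains to fix $\eta$ with $C\eta^2\le\frac12$. ∎

**Lemma 6.** *For all sufficiently small forcing, and all $u\in C^\nu(K)$ with $\int u\,dm=0$,*
$$\|\mathcal L^nu\|_\infty\le Ce^{-cn}\|u\|_{C^\nu}.$$

*Proof.* Let $\bar v=\mathbb Ev_w$. As $V$ is a quadratic form, $\mathbb EV(v_w-\bar v)=\mathbb EV(v_w)-V(\bar v)$. The words ending with $w^0$, and those ending with $w^1$, form a proportion of all words that does not depend on $N$. Averaging Lemma 5 over such words and using the triangle inequality, we get
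$$V(\bar v)\le C\big(\mathbb EV(v_w)-V(\bar v)+\mathbb ER_w\big).$$
Move $V(\bar v)$ to the left. Together with (9) and Lemma 4, this gives constants $c_0,C_0>0$, independent of $N$, such that for small forcing
$$V(\bar v)\le(1-3c_0)V(u)+C_0\mu^{2sN}H(u),\qquad H(\bar v)\le C_0V(u)+C_0\mu^{2sN}H(u).$$
Put $\|u\|_*^2=V(u)+(c_0/C_0)H(u)$. We now fix $N$ so large that these inequalities imply $\|\bar v\|_*^2\le(1-2c_0)\|u\|^2_*$.

We have $\mathcal L^Nu-\bar v=\mathbb E\,(J_w-1)v_w$. Since $s<\nu$, the definitions give $\|\psi v\|_*\le C\|\psi\|_{C^\nu}(\|v\|_*+\|v\|_{L^2})$. By (7)–(9) and Lemma 4, it follows that $\|\mathcal L^Nu-\bar v\|_*=o(1)\|u\|_*$ when $u$ has zero mean. So $\mathcal L^N$ contracts such functions in the norm $\|\cdot\|_*$, and by (8),
$$\|\mathcal L^nu\|_{L^2}\le Ce^{-c_1n}\|u\|_{C^\nu}.$$

The unforced maps $g_w$ have uniformly bounded Lipschitz constants. Hence $\|\mathcal L^j\|_{C^\nu}\le C+o(1)$ for each fixed $j$, with $C$ independent of $j$. Consequently, for any $\delta>0$ and all sufficiently small forcing,
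$$\|\mathcal L^n\|_{C^\nu}\le C_\delta e^{\delta n}. \tag{13}$$
A ball of radius $r$ in $K$ has measure at least $cr^{d}$ for some fixed $d$. Therefore $\|v\|_\infty\le r^\nu\|v\|_{C^\nu}+Cr^{-d/2}\|v\|_{L^2}$. Apply this to $v=\mathcal L^nu$, with $r=e^{-c_1n/d}$ and $\delta<\nu c_1/(2d)$. ∎

**Lemma 7.** *For all sufficiently small forcing the following holds.*

*(a) There is a function $\varrho\ge\frac12$ on $K$ with $\|\varrho\|_{C^{\nu/2}}\le C$, $\ \mathcal L\varrho=\varrho$, and $\int_0^1\varrho(\omega,\theta)\,d\theta=1$ for all $\omega$.*

*(b) For every $y\in K$, the set $\{g_w(y):|w|=n\}$ is $Ce^{-cn}$-dense in $K$.*

*Proof.* By (7) and Lemma 6, the functions $\mathcal L^n1=1+\sum_{j<n}\mathcal L^j(\mathcal L1-1)$ converge uniformly and stay $o(1)$-close to $1$. Interpolation with (13) bounds the limit $\varrho$ in $C^{\nu/2}$. Each $\mathcal L^n1$ has integral $1$ over each circle. This proves (a).

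Take $u\ge0$ supported in a given ball of radius $r$, with $\|u\|_{C^\nu}\le C/r$ and $\int u\,dm\ge cr^d$. Then
$$\mathcal L^nu(y)\ge\tfrac12\int u\,dm-Ce^{-cn}/r .$$
This is positive when $r^{d+1}$ exceeds a constant times $e^{-cn}$. In that case some $g_w(y)$ lies in the ball. ∎

## 4 Proofs of Theorems 1 and 2

### 4.1 Proof of Theorem 1

The transverse part of the cycle comes from the following lemma.

**Lemma 8.** *Let the forcing be small, and let $P\in\hat\Lambda$ be a hyperbolic periodic point of index 1. Then the local strong-unstable leaf of every point $\zeta\in\hat\Lambda$ meets $W^s(P)$ transversely at a point of $\hat\Lambda$.*

Here $W^s(P)$ is the stable manifold of the orbit of $P$.

*Proof.* Near $\pi\zeta$ the leaf projects to a $C^1$ curve transverse to the circles of $K$. Let $I\subset K$ be an arc centred at $\pi P$ with $\pi^{-1}(I)\subset W^s(P)$.

By Lemma 7(b), there are words $w$ of every length $n$ such that $g_w(\pi P)$ is $Ce^{-cn}$-close to $\pi\zeta$. By (7), both halves of the arc $g_w(I)$ have length at least $\mathrm{const}\cdot e^{-cn/2}$. For large $n$ this arc therefore crosses the projected leaf. Finally, $F^n(\pi^{-1}g_wI)\subset\pi^{-1}I$. ∎

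Assume from now on that the forcing is so small that Lemmas 7 and 8 hold.

*Transitivity.* Any non-empty open subset of $\hat\Lambda$ has a preimage under an iterate of $F$ that contains $\pi^{-1}(U)\cap\hat\Lambda$, for some non-empty open $U\subset K$. Hence Lemma 7(b) implies that $\hat\Lambda$ is transitive, and so is $\Lambda_f$.

Now put $\hat J_w=J_w\cdot(\varrho\circ g_w)/\varrho$. By Lemma 7(a), at every point of $K$ the average of $\hat J_w$ over the words of a given length equals $1$. We distinguish two cases.

*Case I: $\hat J_0\equiv\hat J_1\equiv1$.* In the coordinate $\vartheta=\int_0^\theta\varrho(\omega,\theta')\,d\theta'$, all the maps $h_{i,\omega}$ are rotations. Pull $\vartheta$ back to $\hat\Lambda$ by $\pi$, and lift the crossing time to $\mathbb R$. The lift of $F$ becomes
$$(\omega,\vartheta)\mapsto(\sigma\omega,\ \vartheta+\tau(\omega)), \tag{14}$$
where $\sigma$ is the shift. The function $\tau$ depends only on the future, and it is Hölder, uniformly in the forcing. Its Birkhoff sums differ from flight times by a bounded amount, so it is cohomologous to a positive function.

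Points of $\Lambda_f$ correspond to solutions of the forced system, that is, to orbits of (14). Under this identification $f$ is the map $\vartheta\mapsto\vartheta-1$. The maps $\vartheta\mapsto\vartheta-t$ commute with (14), and they induce on $\Lambda_f$ a suspension flow over the shift. This is alternative (i).

*Case II: $\hat J_0\ne1$ on a non-empty open set.* By Lemma 7(b), there is $n$ such that at every $y\in K$ the numbers $\hat J_w(y)$, $|w|=n$, are not all equal. Their mean is $1$. By compactness, their maximum exceeds $1$ and their minimum is below $1$, uniformly in $y$.

Concatenate such words. Note that $\|\mathrm DF^{-|w|}|_{E^c(\zeta)}\|\asymp\hat J_w(\pi\zeta)$ whenever the past of $\zeta$ ends with $w$. We obtain an integer $n_0$ with the following property.

> (∗) For every local strong-stable leaf in $W$ there is a word $w$ of length $n_0$ such that $\|\mathrm DF^{-n_0}|_{E^c}\|>2$ at all points of $\hat\Lambda$ on this leaf whose past ends with $w$.

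The same holds, with another word, for the inequality $\|\mathrm DF^{-n_0}|_{E^c}\|<\frac12$. By compactness, property (∗) is open in the $C^1$ topology.

The map $F^{-n_0}$ takes the set of points described in (∗) onto the intersection of $\hat\Lambda$ with another local leaf. We can therefore repeat the choice indefinitely. It follows that every local leaf contains a point $\zeta\in\hat\Lambda$ with
$$\|\mathrm DF^{-n_0}|_{E^c(F^{-jn_0}\zeta)}\|\ge2\qquad\text{for all }j\ge0. \tag{15}$$
Let $\Lambda^-$ be the union of the orbits of those points that satisfy (15) for all $j\in\mathbb Z$. It is a compact hyperbolic set of index 1, and it depends upper semicontinuously on $F$. The backward orbit of any point satisfying (15) tends to $\Lambda^-$.

In the same way, the opposite inequality gives a non-empty hyperbolic set of index 2. By shadowing, $\hat\Lambda$ contains hyperbolic periodic orbits of index 2.

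Every hyperbolic subset of $\hat\Lambda$ of index 1 is totally disconnected. Otherwise it would contain an arc of a circle, whose preimages would be arcs of unbounded length. Anosov [An] proved that any neighbourhood of a totally disconnected hyperbolic set contains a locally maximal hyperbolic set that includes it. Let $\Lambda'\supset\Lambda^-$ be such a set. It lies in $\hat\Lambda$ and has finitely many basic sets.

By Lemma 8, these basic sets are all homoclinically related within $\hat\Lambda$. Together with finitely many transverse heteroclinic orbits they form a chain-transitive hyperbolic set. By Anosov's theorem again, this set lies in a single basic set $\Lambda_1\subset\hat\Lambda$.

Let $Q\in\hat\Lambda$ be any hyperbolic periodic point of index 2. By Lemma 8, $W^u(Q)$ meets $W^s(\Lambda_1)$ transversely, hence robustly.

For the opposite intersection, let $\tilde F$ be $C^1$-close to $F$. It satisfies (∗), so the local stable manifold of the continuation of $Q$ contains a point $\zeta$ whose backward orbit tends to $\Lambda^-(\tilde F)$. By semicontinuity, $\Lambda^-(\tilde F)$ lies in the continuation of $\Lambda'$. The $\alpha$-limit set of $\zeta$ is chain transitive, so it lies in one of the basic sets of this continuation. Thus $\zeta$ belongs to the unstable set of the continuation of $\Lambda_1$. This proves (ii).

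Finally, in case (i) no periodic point in $\Lambda_f$ is isolated among points of the same period, so none is hyperbolic. The two alternatives therefore exclude each other. ∎

*Proof of Corollary 1.* Case (ii) is open, since a hyperbolic periodic orbit in $\Lambda_f$ persists and excludes (i). For density, it suffices to perturb an autonomous $f$ so as to create such an orbit. We push along the central direction, as in [GS].

Let $\Gamma_f$ be the normally hyperbolic invariant circle of $f$ that continues $L$. By Case I, it carries a $C^1$ angular coordinate $\Theta$ with $\Theta\circ f=\Theta+1$. Extend $\Theta$ to a $C^1$ function near $\Gamma_f$ whose differential, at points of $\Gamma_f$, vanishes on the strong stable and unstable directions. Then $\Theta\circ f-\Theta-1=o(\operatorname{dist}(\cdot,\Gamma_f))$.

Take a polynomial vector field $Y$ with $d\Theta(Y)>0$ on $\Gamma_f$, and let $f_\eta=(\mathrm{id}+\eta Y)\circ f$. The circle $\Gamma_{f_\eta}$ is $O(\eta)$-close to $\Gamma_f$, so on it
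$$\Theta\circ f_\eta-\Theta=1+\eta\,d\Theta(Y)\circ f+o(\eta).$$
Hence the rotation number is not constant near $\eta=0$, and periodic orbits exist for arbitrarily small $\eta$. A further small polynomial perturbation makes one of them hyperbolic.

For the last assertion, note that (C1) and (C2) are open conditions. For a three-dimensional flow with a transverse homoclinic orbit we can arrange that $|\gamma\lambda_1|\neq1$. Then $X$ or $-X$ satisfies (C1); in the latter case we work with $f^{-1}$.

To obtain (C2), multiply $X$ by $1+\eta\psi$, where $\psi$ is supported near one point of $q$ and vanishes on $q$. The equation for $\alpha$ along $q$ becomes $\dot\alpha=-\alpha\,\mathrm DX-\eta\,d\psi$. Let $e^u(t)\neq0$ be a solution of the original variational equation along $q$ that decays as $t\to-\infty$. For large $t$ the new covector satisfies $\alpha(e^u(t))=-\eta\int d\psi(e^u)\,dt$, and we choose $\psi$ so that this integral is non-zero. Since $\|e^u(t)\|\asymp|\gamma|^{t/\ell}$, the number $\Delta$ changes by a non-zero multiple of $\eta$. ∎

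### 4.2 Proof of Theorem 2

Suppose that the period map of (2) is in Case I for arbitrarily small $\varepsilon\ne0$. We fix $s$ and show that $M(s)=0$.

In the coordinates (14), take two points with the same $\vartheta$, with future $0^\infty$, and with pasts $0^\infty1$ and $0^\infty10$. They lie on one strong-stable leaf, so their forward orbits approach each other exponentially. The $\vartheta$-coordinates of their $n$-th preimages differ by $\tau(0^{n-1}10^\infty)-\tau(0^\infty)$, which is exponentially small. So their backward orbits also approach each other exponentially. For $\vartheta$ in a bounded range, the corresponding solutions $\xi_1,\xi_2$ of (2) thus satisfy
$$\|\xi_1(t)-\xi_2(t)\|\le Ce^{-c|t|}. \tag{16}$$

Since the cross form is a contraction, both solutions stay $O(\varepsilon)$-close to the curve $q$, with $\xi_2$ one turn ahead of $\xi_1$. Define their phases $s_j(t)$ by
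$$\alpha(q(s_j))\big(\xi_j(t)-q(s_j)\big)=0,\qquad \xi_j(t)-q(s_j)=O(\varepsilon).$$
By continuity we can choose $\vartheta$ so that $s_1(0)=s$. Differentiating, and using the adjoint equation and $\alpha(X)=1$, we find
$$\dot s_j=1+\varepsilon\,\alpha Y(q(s_j),t)+O(\varepsilon^2). \tag{17}$$

Let $t_*=C_1|\ln|\varepsilon||$ with $C_1$ large. At $t=\pm t_*$, the difference $\xi_2-\xi_1$ is $O(\varepsilon^2)$ by (16). The functions $q$ and $\alpha\circ q$ are $\ell$-periodic there up to $O(\varepsilon^2)$. Hence $s_2-s_1-\ell=O(\varepsilon^2)$ at both of these times.

By (17), for $|t|\le t_*$ we have $s_1=t+s+O(\varepsilon t_*)$ and $s_2=t+s+\ell+O(\varepsilon t_*)$. Integrating $\dot s_2-\dot s_1$ over $[-t_*,t_*]$ gives $\varepsilon M(s)=O(\varepsilon^2t_*^2)$. Letting $\varepsilon\to0$, we obtain $M(s)=0$. This proves the first assertion.

Now let $Y=Y_0\cos\Omega t$, and put $\psi(t)=\alpha Y_0(q(t))$. Then $M\equiv0$ exactly when the Fourier transform of $\psi(t+\ell)-\psi(t)$ vanishes at $\Omega$. This transform is analytic in a strip around the real axis. If its zeros have a real accumulation point, then $\psi$ is $\ell$-periodic. But (1) gives
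$$\psi(t+n\ell)=\alpha Y_0(p(t))+\gamma^{-n}\big(\Delta\,\beta(t)Y_0(p(t))+o(1)\big),\qquad n\to+\infty .$$
So periodicity forces $\beta(t)Y_0(p(t))\equiv0$, which means that $Y_0$ is tangent to $W^s(L)$ at all points of $L$. ∎

## 5 A connecting lemma

In this section $X$ is Lorenz-like and satisfies (C4). Let $L$ be the periodic orbit over $u_0$, and $\Gamma_f$ the invariant circle that continues it.

Singular hyperbolicity persists in the following form [TS]. Every $f$ that is $C^1$-close to $\phi_1$ has an invariant line field $E^{ss}$ on $\mathcal D$, continuous in the point and in $f$. The Jacobian $\mathcal J_j$ of the map induced by $\mathrm Df^j$ on $\mathbb R^3/E^{ss}$ satisfies
$$\mathcal J_j\ge ce^{2\kappa j}, \tag{18}$$
with $c,\kappa>0$ independent of $f$.

We treat a family $f_a$, $|a|\le1$, as a single map $\mathbf f(a,\xi)=(a,f_a(\xi))$ of $\mathbf D=[-1,1]\times\mathcal D$. Put
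$$\mathbf W=\{(a,\xi):\xi\in W^s(\Gamma_{f_a})\}.$$
As in Section 2, each $f_a$ is the period map of a forced system that depends continuously on $a$. We first show that a connected set disjoint from $\mathbf W$ contains few distinguishable orbits.

**Lemma 9.** *There is $\delta_0>0$, and for every $\delta>0$ there is $C_\delta$, with the following property. Given $n\geq1$, let $\mathbf f$ be sufficiently $C^1$-close to $\mathrm{id}\times\phi_1$. Then every path-connected set $S\subset\mathbf D\setminus\mathbf W$ of diameter at most $\delta_0$ can be split into at most $C_\delta n$ parts, each of whose first $n$ images has diameter at most $\delta$.*

*Proof.* *Step 1: barriers.* Given $\delta'>0$, choose a finite $\delta'$-dense set of preimages of $u_0$. The corresponding level curves, multiplied by $S^1$, are compact pieces of the stable manifold of the normally hyperbolic torus $L\times S^1$. They persist under small forcing, and their continuations separate $[-1,1]\times\Pi\times S^1$. Hence $u$ varies by at most $3\delta'$ along any path of crossings of $\Pi$ by solutions that start outside $\mathbf W$.

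*Step 2: the first crossings from $S$ lie near at most two level curves.* If $S$ meets $\Pi$, then each of its points crosses $\Pi$ at a small time, of either sign, that depends continuously on the point. We call this the first crossing, and Step 1 applies.

Otherwise, the first positive crossing time is defined and continuous on an open subset $S'$ of $S$, and it tends to infinity at the boundary of $S'$. If $S'=S$, then Step 1 applies again.

If $S'\neq S$, every point of $S'$ is joined in $S'$ to points with arbitrarily large crossing time. For small forcing, such crossings are close to $M_1$ or $M_2$. Indeed, in the limit we get a point of $\Pi$ whose backward orbit stays in $\mathcal D$ and misses $\Pi$, and hence tends to $O$. So in this case all first crossings have $u$ within $4\delta'$ of $u(M_1)$ or $u(M_2)$.

*Step 3: the count for the flow.* For a level curve $l$, let $E(l)$ be the set of $\xi\in\mathcal D$ for which there is $t_1\in[-1,n]$ with the following properties: $\phi_t\xi\notin\Pi$ for $0<t<t_1$, and either $\phi_{t_1}\xi\in l$ or $t_1=n$.

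By compactness there is $t_0=t_0(\delta)$ such that $\phi_t\xi$ is $\delta/8$-close to $O$ for $t_0\le t\le t_1-t_0$. The maps $\phi_t|_l$, $t\ge0$, are equicontinuous, uniformly in $l$, because nearby points of $l$ lie on one strong-stable leaf after a small time shift. Therefore the orbit of $\xi$ on $[0,n]$ is determined to within $\delta/2$ once $\xi$, $t_1$ and $\phi_{t_1}\xi$ are known to a precision that depends only on $\delta$. The number of possibilities is at most a constant, depending on $\delta$, times $n$.

With $n$ fixed, let $\delta'$ and the forcing tend to zero. By Step 2 and compactness, $S$ lies in an arbitrarily small neighbourhood of a set $[-1,1]\times(E(l_1)\cup E(l_2))$. The lemma follows from Step 3, after also subdividing the range of $a$. ∎

**Lemma 10.** *There are an integer $k\ge3$ and a $C^k$-neighbourhood of $\mathrm{id}\times\phi_1$ in which the following holds. If $\sigma:[0,1]^d\to\mathbf D\setminus\mathbf W$ is a $C^k$ map, with $d=1$ or $2$, then the $d$-volume of $\mathbf f^j\circ\sigma$, counted with multiplicity, is at most $Ce^{\kappa j}$. The constant $C$ depends only on the $C^k$-norm of $\sigma$.*

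*Proof.* Call a map of $[0,1]^d$ a *$\delta$-chart* if its derivatives of orders $1,\dots,k$ are bounded by $\delta$. We use Yomdin's lemma [Yo, Gr] in the following form. There is $C_k$ such that, for any $R\ge1$, any $R\delta$-chart $\sigma$ in $\mathbb R^4$ and any ball of radius $\delta$, the preimage of the ball is covered by the images of at most $C_kR^{2/k}$ maps $\psi:[0,1]^d\to[0,1]^d$ for which $\sigma\circ\psi$ is a $\delta$-chart.

Let $R_0\ge1$ bound $\|\mathrm D\mathbf f\|$. Choose $k$, and then $N$, so that $C_k(2R_0^N)^{2/k}\le e^{\kappa N/2}$. If $\sigma$ is a $\delta$-chart, then the derivatives of $\mathbf f^N\circ\sigma$ are bounded by $R_0^N\delta+O(\delta^2)$, uniformly for $\mathbf f$ in a $C^k$-bounded set. Fix $\delta<\delta_0/2$ so that this bound is at most $2R_0^N\delta$. Finally, choose a multiple $n$ of $N$ with $C_\delta n\le e^{\kappa n/2}$, and take the neighbourhood so small that Lemma 9 applies.

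Let $\sigma$ be a $\delta$-chart that avoids $\mathbf W$, and split its image by Lemma 9. For each part apply Yomdin's lemma $n/N$ times, using balls that contain its images at times $N,2N,\dots,n$. This reparametrises $\mathbf f^n\circ\sigma$ by at most $e^{\kappa n}$ $\delta$-charts. They avoid $\mathbf W$, so the procedure can be repeated. Each $\delta$-chart has bounded volume, and any $C^k$ map can be subdivided into a number of $\delta$-charts controlled by its norm. ∎

Let $\mathcal V\subset\mathcal U$ be an open $C^k$-neighbourhood of $\phi_1$ such that Lemma 10 applies to $\mathrm{id}\times f$ for $f\in\mathcal V$, and to all families close enough to it.

**Lemma 11 (connecting lemma).** *Let $f\in\mathcal V$.*

*(a) The manifold $W^s(\Gamma_f)$ is dense in $\mathcal D$.*

*(b) There are diffeomorphisms $\psi$, arbitrarily $C^\infty$-close to the identity, such that for $\psi\circ f$ the manifold $W^u(O)$ meets $W^s(\Gamma_{\psi\circ f})$ transversely.*

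*Proof.* By (18), the area of any small disc transverse to $E^{ss}$ grows at least like $e^{2\kappa j}$. By Lemma 10, the disc must meet $W^s(\Gamma_f)$. This proves (a); the use of area expansion here follows [TS].

For (b), let $\sigma:[0,1]\to W^u_{loc}(O)$ be a short arc disjoint from all its iterates. Let $e$ be a constant unit vector that is transverse, along the arc, to the plane spanned by $E^{ss}$ and $\sigma'$. Take a smooth function $0\le\chi\le1$ that equals $1$ on the arc and is supported in a thin neighbourhood of it. For small $\eta>0$, set
$$f_a=(\mathrm{id}+a\eta\chi e)\circ f,\qquad\Phi_j(a,s)=f_a^j(\sigma(s)+a\eta e).$$
The support of $\chi$ misses the backward iterates of the arc, so $\Phi_0(a,s)$ lies in the unstable manifold of $O$ for $f_a$. By the chain rule,
$$\partial_a\Phi_j=\eta\sum_{i=0}^j\chi_i\,\mathrm Df_a^{j-i}(\Phi_i)\,e,\qquad\chi_0=1,\quad\chi_i=\chi(f(\Phi_{i-1})).$$
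Given any $i_0$, we can choose first the support of $\chi$, and then $\eta$, so that $\chi_i=0$ for $0<i<i_0$.

Take the exterior product of the $i$-th term with $\partial_s\Phi_j=\mathrm Df_a^{j-i}\,\partial_s\Phi_i$, and project to $\mathbb R^3/E^{ss}$. The result is the projected area of $\eta\chi_ie\wedge\partial_s\Phi_i$ multiplied by $\mathcal J_j/\mathcal J_i$, where the Jacobians are evaluated at $\Phi_0$. Therefore
$$\|\partial_a\Phi_j\wedge\partial_s\Phi_j\|\ge\eta\,\mathcal J_j\Big(c_0-\sum_{i\ge i_0}\frac{\|\partial_s\Phi_i\|}{\mathcal J_i}\Big), \tag{19}$$
with $c_0>0$ independent of $\chi$ and of small $\eta$.

Suppose that the surface $(a,\Phi_0(a,s))$ avoids $\mathbf W$. Lemma 10 with $d=1$ gives $\int\|\partial_s\Phi_i\|\,ds\le Ce^{\kappa i}$ for every $a$, with $C$ independent of $\chi$ and of small $\eta$. By (18), the integral over $(a,s)$ of the sum in (19) is then at most $Ce^{-\kappa i_0}$. If $i_0$ was chosen large, the bracket in (19) exceeds $c_0/2$ on a set of positive measure that does not depend on $j$. So the area of $\Phi_j$ grows at least like $e^{2\kappa j}$. This contradicts Lemma 10 with $d=2$.

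Hence, for every small $\eta$, some $f_a$ has an orbit in $W^u(O)\cap W^s(\Gamma_{f_a})$. This orbit accumulates only on $O$ and $\Gamma_{f_a}$, so a small local rotation at one of its points makes the intersection transverse. ∎

## 6 Proof of Theorem 3

The divergence is negative, so $|\gamma\lambda_1|<1$. All homoclinic orbits of $L$ are transverse, by singular hyperbolicity. To find one that satisfies (C2), we use the unbounded flight time near $O$, as in [LMP, AMV].

By (C3), the strong-stable leaves of the unforced return map on $\Pi\times\mathbb R$ form a $C^1$ foliation. The quotient map is
$$(u,\theta)\mapsto(\mathcal G(u),\ \theta+r(u)).$$
The function $r$ is $C^1$ for $u\ne0$ and differs from the flight time by a bounded amount. So $r(u)\to+\infty$ as $u\to0$. Project the local strong-unstable leaves of the points over $L$ to the quotient, and iterate forward. We call the smooth pieces so obtained *arcs*. Each arc is the graph of a $C^1$ function over an open interval.

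A point of an arc that lies over $u_0$ corresponds to $L$ or to a homoclinic orbit. By (6), such a homoclinic orbit satisfies (C2) exactly when the slope of the arc at this point differs from that of the projected local leaf. Here it does not matter whether we use the present projection or that of Lemma 1. Their holonomies agree on $W$, and so have the same derivative there.

Suppose that (C2) fails for all homoclinic orbits. Then all arcs have the same slope over $u_0$, and hence over each preimage of $u_0$. The preimages are dense, so any two arcs differ by a constant over their common interval.

By (C4), some arc passes over $0$. Its images give, for each point of the forward orbit of $\mathcal G(+0)$, an arc that tends to infinity at this point. By (C4) again, another arc passes over one of these points, and is bounded near it. This is a contradiction. So (C2) holds for some homoclinic orbit.

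*Part (a).* By Lemma 11(a), there are points arbitrarily close to $O$ whose orbits tend to $\Gamma_f\subset\Lambda_f$. Since $\Lambda_f$ is transitive, all its points are attainable from $O$ by pseudo-orbits with arbitrarily small jumps.

*Part (b).* By Corollary 1 and Lemma 11(b), an open and dense set of maps in $\mathcal V$ are in case (ii) and have a transverse intersection of $W^u(O)$ with $W^s(\Gamma_f)$. Take such a map and a periodic point $P\in\Lambda_1$.

By the inclination lemma, $W^u(O)$ accumulates in $C^1$ on a strong-unstable leaf of $\Gamma_f$. By Lemma 8, it therefore meets $W^s(P)$ transversely.

Conversely, $W^u(P)$ crosses the box, so it meets $W^s(\Gamma_f)$ transversely and also accumulates on a strong-unstable leaf of $\Gamma_f$. Every such leaf meets $W^s(O)$ transversely. This holds for the flow by (C4), and by compactness it persists if $\mathcal V$ is small.

Thus $O$ is homoclinically related to $\Lambda_1$, and both lie in one basic set $\Lambda_1'$. This set forms a robust cycle with any index-2 periodic orbit $Q\subset\Lambda_f$. All points of the cycle are attainable from $O$, so the cycle lies in $\mathcal A_f$.

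Finally, $W^u(Q)$ meets $W^s(O)$ transversely, since $W^s(O)$ is dense in $W^s(\Lambda_1')$. Take a point of $W^u(\Lambda_1')\cap W^s(Q)$. It is a limit of points of $W^u(O)$ whose backward orbits stay close to its backward orbit or to $\Lambda_1'$. An arbitrarily small perturbation supported near this point therefore connects $W^u(O)$ with $W^s(Q)$. ∎

*Proof of Corollary 2.* By Theorems 2 and 3(a), it suffices to check that $Y_0=(0,x,0)$ is not everywhere tangent to $W^s(L)$ along $L$.

Suppose that it is, and write $\beta=(\beta_1,\beta_2,\beta_3)$. Then $x\beta_2\equiv0$ on $L$. The function $x(t)$ is analytic and not identically zero, so $\beta_2\equiv0$. The second component of the adjoint equation now gives $10\beta_1+x\beta_3=0$, and in particular $\beta_3\ne0$.

Substituting this into $\beta(X)=0$ yields $x^2=\frac83z$ on $L$. Differentiating, we get $20\,x(y-x)=\frac83\,x(y-x)$, so $x\dot x\equiv0$. Hence $x$ is constant on $L$, and then so are $y$ and $z$. This is impossible for a periodic orbit. ∎
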